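\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmarginratio=1:1, totalheight=22 true cm, totalwidth=16 true cm]{geometry}
\usepackage{hyperref}

\title{Finiteness of the strong core for difference equations of order one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{definition}
\newtheorem{ex}[theo]{Example}

\renewcommand{\theenumi}{\roman{enumi}}
\newcommand{\s}{\sigma}
\newcommand{\pis}{\pi_0^\sigma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\ssetale}{strongly $\sigma$-\'etale}

\begin{document}

\begin{abstract}
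We determine when a finitely generated difference field of transcendence degree one and characteristic zero has infinitely many strongly \'etale field extensions. This happens only for automorphisms of curves, isogenies of one-dimensional groups and Hecke correspondences on Shimura curves. In all other cases one finite Galois extension decides the compatibility problem, and the corresponding equation defines a finite union of strongly minimal sets.
\end{abstract}

\maketitle

\section*{Introduction}

\subsection*{The strong core of an algebraic closure}

Toma\v{s}i\'c and Wibmer \cite{TW} attach to an extension $L|K$ of difference fields its \emph{strong core} $\pis(L|K)$, the union of its \ssetale{} subextensions. They show that it is the first layer of Babbitt's decomposition and that it decides whether two extensions are compatible. The largest strong core over $K$ is that of an algebraic closure $\bar K$. Its Galois group serves as a fundamental group of $K$, and in model theory it accounts for the gap between types and quantifier-free types \cite[Theorem 1.4]{CH17}. As $\bar K$ is not finitely $\s$-generated, the general theory gives no bound on its size. For the Mahler operator it is infinite (\cite{Roq}, \cite[Example 1.28]{TW}).

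We decide when it is finite for all algebraic difference equations $f(z,\s(z))=0$ of order one in characteristic zero. Let $k$ be an algebraically closed inversive difference field of characteristic zero, and let $K|k$ be finitely $\s$-generated of transcendence degree one. Our main result, Theorem \ref{theo: main}, states that \emph{$\pis(\bar K|K)$ is a finite extension of $K$ unless $\bar K$ contains one of the following:
\begin{itemize}
\item the function field of a curve on which $\s$ acts as an automorphism, the curve having positive genus or two periodic points;
\item a non-constant solution of $\s(z)^m=cz^n$, or of the analogous equation on an elliptic curve;
\item a non-constant point $a$ of a Shimura curve such that $a$ and some $\s^r(a)$ are related by a Hecke correspondence.
\end{itemize}
In each of these cases it is infinite.}

So, apart from this list, there is a bound on the number of pairwise incompatible extensions of $K$. Moreover, an equation of order one with no solution on the list has Morley rank at most one in the unstable theory $\mathrm{ACFA}_0$ of difference closed fields.

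\subsection*{Earlier work}

Chatzidakis and Hrushovski \cite{CH99,CH17} study finite $\s$-stable extensions through the motion of their ramification divisors, and they describe them completely for equations on semi-abelian varieties. We use this idea in Lemma \ref{lemma: wandering}. Equations $\s(z)=f(z)$ with a rational function $f$ are studied in \cite{Med,MS}. When $\s$ is trivial on $k$, our theorem for these equations is essentially Pakovich's theorem on the maximal orbifold of a rational function \cite{Pak}. Correspondences that are \'etale in both directions are classified by Margulis' commensurator theorem (\cite{Mar}, see also \cite{Moc}).

To our knowledge no classification was available for correspondences that are ramified and multivalued in both directions. Two difficulties appear there. First, $K$ is an infinite tower of function fields, and the layers of the strong core need not be defined at a common level of this tower. We overcome this by working with the groups generated by inertia along escaping orbits. Second, an infinite cover can be invariant without any visible constraint on the ramification of the correspondence. This is a question about curves alone.

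\subsection*{Infinite covers of curves}

We prove that if an infinite Galois cover of a curve descends along a family of finite maps, then these maps have, up to \'etale covers, a common quotient orbifold with infinite fundamental group (Theorem \ref{theo: descent}). The statement is in the spirit of Shafarevich maps \cite{Kol}, and no assumption is made on the Galois group. The proof treats amenable and non-amenable groups separately, as does Margulis' normal subgroup theorem. It uses the bounded harmonic functions of Lyons and Sullivan \cite{LS} and the harmonic maps to Hilbert spaces of Mok, Korevaar--Schoen and Shalom \cite{Mok,KS,Sha}.

\subsection*{Structure of the paper}

Section \ref{section: places} relates strong cores to places. In Section \ref{section: curve} we turn an infinite strong core into an infinite cover of a single curve. Section \ref{section: covers} contains the descent theorem, and Section \ref{section: main} the main theorem. The applications to compatibility and to strongly minimal sets, together with a family of examples, are in Section \ref{section: applications}.

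\section{Strong cores and places}\label{section: places}

We use the terminology of \cite{TW}. Throughout, $k$ and $K$ are as in the introduction, and $F$ is an algebraic closure of $K$ with an extension of $\s$. Then $\s$ is an automorphism of $F$, and the inversive closure $K^*$ lies in $F$.

A finite $\s$-field extension $L|K$ is \emph{\ssetale{}} if $\s$ preserves $K$-linear independence in $L$, or equivalently if $L$ is linearly disjoint from $K^*$ \cite[Proposition 1.2]{TW}. The union $\pis(F|K)$ of these extensions is also the union of those that are Galois \cite[Proposition 1.34 and its proof]{TW}. Any other extension of $\s$ to $F$ has the form $\s g$ with $g\in\Gal(F/K)$. Hence the field $\pis(F|K)$ does not depend on the extension chosen.

A \emph{function field} is a subfield of $F$ that is finitely generated and transcendental over $k$. All places are trivial on $k$. Since their residue field is $k$, the stabilizer of a place $v$ of $F$ in $\Gal(F/B)$ is its inertia group. Thus an extension of a function field $B$ is unramified at $v$ if and only if this stabilizer fixes it pointwise. The extension has \emph{finite branch locus} if it is unramified above almost all places of $B$.

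\subsection{Orbifolds}

An \emph{orbifold} $(B,\nu)$ is a function field together with a function $\nu$ from its places to $\{1,2,\ldots,\infty\}$ that is almost everywhere $1$. Its Euler characteristic is
$$\chi(B,\nu)=2-2g_B-\sum_x(1-1/\nu(x)).$$
Let $\Omega(B,\nu)$ be the compositum of the finite extensions of $B$ whose ramification indices above $x$ divide $\nu(x)$ whenever $\nu(x)<\infty$. By uniformization, this Galois extension is infinite if and only if $\chi(B,\nu)\leq0$, and then its inertia groups above $x$ have order $\nu(x)$. If $Y$ is a smooth curve with function field in $F$, we write $\Omega(Y)$ for the maximal extension of $k(Y)$ that is \'etale over $Y$.

Let $(B',\mu)$ be an orbifold with $B\subset B'$. Write $r(y|x)$ for the ramification index of a place $y$ of $B'$ over the place $x$ below it. The Riemann--Hurwitz formula gives
\begin{equation}\label{eq: RH}
[B':B]\,\chi(B,\nu)-\chi(B',\mu)=\sum_y\Big(\frac{r(y|x)}{\nu(x)}-\frac1{\mu(y)}\Big).
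\end{equation}
If all terms on the right vanish, we say that $(B',\mu)$ \emph{covers} $(B,\nu)$. In that case $\Omega(B',\mu)=\Omega(B,\nu)$.

\begin{defi}
The automorphism $\s$ of $F$ is \emph{special} if there is an orbifold $(B,\nu)$ with $\chi(B,\nu)\leq0$ and $\s(\Omega(B,\nu))=\Omega(B,\nu)$.
\end{defi}

The following lemma allows us to return from the complex numbers to $k$.

\begin{lemma}\label{lemma: intersection}
Suppose $k\subset\C$ and let $F\C$ be the fraction field of $F\otimes_k\C$. Let $(B_i)$ be function fields with $\bigcap B_i\C\neq\C$. Then $B=\bigcap B_i$ is a function field, $B\C=\bigcap B_i\C$, and the groups $\Gal(F/B_i)$ generate $\Gal(F/B)$.
\end{lemma}
\begin{proof}
The group $\Gamma$ generated by the $\Gal(F/B_i)$ acts on $F\C$ with fixed field $\bigcap B_i\C$. Each $B_i\C$ is finite over this field, so $\Gal(F/B_i)$ has finite index in $\Gamma$. Hence $B=F^\Gamma$ is a function field, and $\Gamma$ is a compact group, equal to $\Gal(F/B)=\Gal(F\C/B\C)$.
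\end{proof}

\subsection{Markov generators}

For a function field $A$ put $A_i=\s^i(A)$. For an interval $I\subset\Z$, let $A_I$ be the compositum of the $A_i$ with $i\in I$. We call $A$ \emph{Markov} if there are integers $d$ and $e$ with
$$[A_{[i,j+1]}:A_{[i,j]}]=d\quad\text{and}\quad[A_{[i-1,j]}:A_{[i,j]}]=e\quad\text{for all }i\leq j.$$
In general these degrees depend only on $j-i$ and are non-increasing in it. So $D_{[0,r]}$ is Markov for every function field $D$ and all large $r$. This is the classical construction of the limit degree \cite{Coh}; compare also \cite{Wil,CH12}. The ratio $[A_{[0,1]}:A_0]/[A_{[0,1]}:A_1]$ does not change when $A$ is replaced by a finite extension. Hence $d/e$ depends only on $\s$.

\emph{We fix a Markov function field $A$ with $K=A_{[0,\infty)}$}, so that $K^*=A_\Z$. We write
$$U_I=\Gal(F/A_I),\quad U_i=U_{[i,i]},\quad P_j=U_{(-\infty,j]},\quad V_i=U_{[i,\infty)},\quad U_*=U_\Z,$$
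and $\alpha(g)=\s g\s^{-1}$, so that $\alpha(U_I)=U_{I+1}$. Counting degrees shows that $A_{(-\infty,j]}$ and $A_{[i,\infty)}$ are linearly disjoint over $A_{[i,j]}$. Equivalently, $U_{[i,j]}=P_jV_i$.

\begin{lemma}\label{lemma: cores}
Let $M_i=\pis(F|A_{[i,\infty)})$ and $M=\pis(F|K^*)$. Then $M_i$ is Galois over $A_{[i,\infty)}$ and linearly disjoint from $K^*$. Moreover $M_iK^*=M$ and $M_{i-1}=M_iA_{i-1}$.
\end{lemma}
\begin{proof}
The first sentence was recalled above, and clearly $M_iK^*\subset M$. Let $K^*(b)$ be a finite $\s$-field extension of $K^*$. It is inversive, so it is generated by each $\s^n(b)$. For large $n$ the minimal polynomial of $\s^n(b)$, and a polynomial expressing $\s^{n+1}(b)$ through $\s^n(b)$, have coefficients in $A_{[i,\infty)}$. Then $A_{[i,\infty)}(\s^n(b))$ is a $\s$-field linearly disjoint from $K^*$, so $\s^n(b)\in M_i$. Thus $M_iK^*=M$.

The field $M_iA_{i-1}$ is a union of finite $\s$-field extensions of $A_{[i-1,\infty)}$ that are linearly disjoint from $K^*$, so it lies in $M_{i-1}$. Both fields have compositum $M$ with $K^*$, hence they agree.
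\end{proof}

Put $N_i=\Gal(F/M_i)$ and $N=\Gal(F/M)$. Then $N_i$ is normal in $V_i=U_*N_i$, and
\begin{equation}\label{eq: groups}
\alpha(N_i)=N_{i+1},\qquad N_{i-1}=N_i\cap U_{i-1},\qquad U_{[i,j]}=P_jN_i,\qquad P_j\cap N_i=N\quad(i\leq j).
\end{equation}
In particular $\bigcap_iN_i=N$, and $[\pis(F|K):K]=[U_*:N]$. The field $M$ is the same for $\s$ and $\s^{-1}$. Applying the lemma to $\s^{-1}$ and $A_{(-\infty,j]}$, we obtain closed subgroups $N_j^-\subset P_j$ with $N_j^-\cap U_*=N$.

\subsection{The graph of places}

For a place $v$ of $F$, let $v_i$ be the place $a\mapsto v(\s^i(a))$ of $A$. Consider the directed graph whose vertices are the places of $A$ and whose edges are the places of $A_{[0,1]}$. The source and the target of an edge $y$ are $y_0$ and $y_1$, defined by the same formula. Every place $v$ of $F$ gives a bi-infinite path. Its $i$-th edge is the place $c\mapsto v(\s^i(c))$ of $A_{[0,1]}$, which leads from $v_i$ to $v_{i+1}$. Paths are always directed.

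An edge is \emph{regular} if it is unramified over both $A_0$ and $A_1$, and \emph{critical} otherwise. There are finitely many critical edges. Counted with ramification, each vertex has $d$ outgoing and $e$ incoming edges.

\begin{lemma}\label{lemma: paths}
Let $v$ be a place of $F$.
\begin{enumerate}
\item Given an infinite path ending at $v_i$, there is $u\in N_i$ such that the path of $uv$ up to time $i$ is the given one. Given an infinite path starting at $v_j$, there is likewise $u\in P_j$ such that the path of $uv$ from time $j$ on is the given one.
\item Let $g\in U_i$ fix $v$, and let $I$ be an interval containing $i$. If the edges of $v$ between times in $I$ are regular, then $g\in U_I$.
\end{enumerate}
\end{lemma}
\begin{proof}
The group $U_i=U_{[i-1,i]}N_i$ is transitive on the places of $F$ above $v|_{A_i}$. So an element of $N_i$ moves $v$ to a place with any prescribed edge ending at $v_i$. Continue with $N_{i-1}, N_{i-2},\ldots$, which do not change the edges already chosen, and use compactness. The forward case is the same. For (ii), if $g\in U_l$ and the $l$-th edge is regular, then $A_{[l,l+1]}|A_l$ is unramified at $v$, so $g\in U_{l+1}$. The backward step is analogous.
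\end{proof}

\begin{lemma}\label{lemma: wandering}
If $g\in V_i$ fixes a place $v$ for which $\{v_j\,|\ j\geq i\}$ is infinite, then $g\in N_i$. If $g\in P_j$ fixes a place $v$ for which $\{v_i\,|\ i\leq j\}$ is infinite, then $g\in N_j^-$.
\end{lemma}
\begin{proof}
Let $L=A_{[i,\infty)}(b)$ be \ssetale{} over $A_{[i,\infty)}$. Since $\s$ preserves linear independence, every $\s^n(b)$ generates $L$. The extension $A_i(b)|A_i$ has finitely many branch points, so $A_{i+n}(\s^n(b))|A_{i+n}$ is unramified at $v$ for some $n\geq0$. Then $g$ fixes $\s^n(b)$, hence $L$. The second claim is the first one for $\s^{-1}$.
\end{proof}

\section{Descending the strong core to a curve}\label{section: curve}

\emph{In this section we assume $d\leq e$.} The goal is Proposition \ref{prop: curve}, which produces an infinite cover of one fixed curve from an infinite strong core.

\subsection{Free and trapped vertices}

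A vertex is \emph{trapped} if it can be reached from only finitely many vertices along regular edges. Otherwise it is \emph{free}. By K\"onig's lemma, a free vertex is the end of an infinite path with regular edges and distinct vertices. The count in the next lemma is similar to that in \cite[Section 2.1]{Bel}.

\begin{lemma}\label{lemma: trapped}
\begin{enumerate}
\item There is a finite set $\Phi$ of vertices such that every edge whose target is free and outside $\Phi$ is regular and has a free source.
\item If $d<e$, there are only finitely many trapped vertices.
\item Only finitely many trapped vertices are the start of a path containing a critical edge.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $c$ be $e$ times the number of critical edges. Any finite set of trapped vertices lies in a finite set $S$ of trapped vertices that contains the source of each regular edge with target in $S$. There are at least $e|S|-c$ such edges, and at most $d|S|$ edges have their source in $S$. Hence $(e-d)|S|\leq c$, and at most $c$ edges leave $S$. This proves (ii). It also shows that at most $c$ edges lead from a trapped vertex to a free one, which gives (i).

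For (iii), follow the path up to its first edge that is critical or has a free target. The source of this edge is trapped, so there are finitely many possibilities for the edge, and for each of them finitely many for the starting vertex.
\end{proof}

The next lemma is a version of \cite[Theorem 1]{Bel} in which $\s$ may act on $k$. The use of logarithmic differentials goes back to Jouanolou and Hrushovski; see \cite{BMT}.

\begin{lemma}\label{lemma: components}
If $d=e$ and the graph has infinitely many finite connected components, then $\s$ is special.
\end{lemma}
\begin{proof}
Let $S_0,S_1,\ldots$ be finite components without critical edges. For $j\geq1$ choose a differential $\omega_j$ of $A$ whose only poles are simple ones, with residue $1/|S_j|$ on $S_j$ and $-1/|S_0|$ on $S_0$. Fix $n$. If a place of $A_{[0,n]}$ lies above $S_j$ with respect to one of $A_0,\ldots,A_n$, then it does so with respect to all of them, and it is unramified over each. So $\s^i(\omega_j)-\omega_j$ is a regular differential of $A_{[0,n]}$ for $i\leq n$. Regular differentials form a space of finite dimension. Hence there are two linearly independent combinations $\sum c_j\omega_j$, each of which equals $\sum c_j\s^i(\omega_j)$ for all $i\leq n$. Their ratio is a non-constant element of $B_n=A_0\cap\cdots\cap A_n$.

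The groups $U_0,\ldots,U_n$ generate an open subgroup of $\Gal(F/B_n)$ with fixed field $B_n$, hence the whole group. Each of them preserves the set of places $v$ with $v_0\in S_j$. So $S_j$ is a union of fibres of $A|B_n$. The Riemann--Hurwitz formula, applied to three such fibres, gives
$$2g_A-2\geq[A:B_n]-|S_0|-|S_1|-|S_2|.$$
Thus $B=\bigcap_nB_n$ is a function field. We have $B\subset\s(B)$, and since $d=e$ both fields have the same index in $A_{[0,1]}$. So $\s(B)=B$. The images of $S_0$ and $S_1$ are disjoint finite $\s$-stable sets of places of $B$. Take $\nu=\infty$ on them and $\nu=1$ elsewhere.
\end{proof}

\subsection{Escaping inertia}

Let $\I_j$ be the set of all $g\in P_j$ that fix some place $v$ such that $v_i$ leaves every finite set as $i\to-\infty$. This set is stable under inversion and under conjugation by $P_j$, and $\alpha(\I_j)=\I_{j+1}\subset\I_j$. Let $R_j\subset P_j$ be the closed subgroup generated by $\I_j$ and $N$. By Lemma \ref{lemma: wandering} we have $R_j\subset N_j^-$, so
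\begin{equation}\label{eq: R}
R_j\cap U_*=N\qquad\text{and}\qquad\bigcap_jR_j=N.
\end{equation}

\begin{lemma}\label{lemma: index}
There is $t\geq1$ with $R_0\cap P_t\subset R_1$. In particular, $R_1$ is open in $R_0$.
\end{lemma}
\begin{proof}
As $j\to-\infty$, the images of $R_j\cap P_0$ in the finite set $P_0/P_1$ increase. So they are constant for $j\leq1-t$, for some $t\geq1$. Let $n\geq t$. Applying $\alpha^n$ to the cases $j=-n$ and $j=1-n$ gives $(R_0\cap P_n)P_{n+1}=(R_1\cap P_n)P_{n+1}$. Hence $R_0\cap P_n\subset R_1(R_0\cap P_{n+1})$. By iteration and compactness, $R_0\cap P_t\subset R_1(R_0\cap U_*)=R_1$.
\end{proof}

\begin{lemma}\label{lemma: spreading}
\begin{enumerate}
\item If $g\in U_{[i,j]}$ fixes a place $v$ with $v_i$ free, then $ugu^{-1}\in\I_j$ for some $u\in N_i$.
\item For every $g\in\I_0$ there is $s\geq0$ with the following property. For all $i\leq-s$ and all $u\in N_i$, there is $w\in N_{i-1}$ such that $(wu)g(wu)^{-1}\in\I_0$.
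\end{enumerate}
\end{lemma}
\begin{proof}
(i) By Lemma \ref{lemma: paths} (i), choose $u\in N_i$ such that the path of $uv$ up to time $i$ has regular edges and distinct vertices. The element $ugu^{-1}\in U_{[i,j]}$ fixes $uv$, so it lies in $P_j$ by Lemma \ref{lemma: paths} (ii).

(ii) Let $v$ witness that $g\in\I_0$. There is $s\geq 0$ such that for $i\leq-s$ all edges of $v$ before time $i$ are regular and $v_i\notin\Phi$. In particular $v_i$ is free. Let $u\in N_i$. Then $ugu^{-1}\in U_{[i,0]}$ fixes $uv$, and $(uv)_i=v_i$. By Lemma \ref{lemma: trapped} (i), the edge of $uv$ ending at time $i$ is regular and has a free source. So $ugu^{-1}\in U_{[i-1,0]}$, and (i) applies with $i-1$ in place of $i$.
\end{proof}

\begin{prop}\label{prop: group}
For some $s\geq0$, the set $R_0N_{-s}$ is a group.
\end{prop}
\begin{proof}
The group $N$ normalizes $\I_0$ and lies in the open subgroup $R_1$ of $R_0$. So there are finitely many elements of $\I_0$ such that every coset $gR_1$ in $R_0$ is represented by a product of them. Choose $s$ as in Lemma \ref{lemma: spreading} (ii) for all of these elements.

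Let $i\leq-s$ and $j\geq0$, and let $G$ be the group generated by $R_j$ and $N_{i-1}$. Let $h$ be the image under $\alpha^j$ of one of the chosen elements, and let $u\in N_i$. By the choice of $s$ we have $wuh=h'wu$ with $w\in N_{i-1}$ and $h'\in\I_j$. Hence $uh\in GN_i$, that is, $GN_ih\subset GN_i$. Products of such $h$ represent all cosets of $R_{j+1}$ in $R_j$. Therefore
\begin{equation}\label{eq: step}
N_iR_j\subset GN_iR_{j+1}.
\end{equation}

Now pass to a finite quotient of $U_0$ by an open normal subgroup, keeping the same notation for images. We show that $R_jN_i$ is a group for all $i\leq-s$ and $j\geq0$. If $-i$ is large then $N_i=N\subset R_j$, and if $j$ is large then $R_j=N\subset N_i$. So only finitely many pairs $(i,j)$ remain, and by descending induction on $j-i$ we may assume the claim for $(i-1,j)$ and $(i,j+1)$. Then $G=R_jN_{i-1}$, and (\ref{eq: step}) gives
$$N_iR_j\subset R_jN_{i-1}N_iR_{j+1}=R_jN_iR_{j+1}=R_jR_{j+1}N_i=R_jN_i.$$
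This proves the claim. The compact set $R_0N_{-s}$ is a group in every finite quotient of $U_0$, so it is a group.
\end{proof}

\begin{prop}\label{prop: curve}
Suppose that $\pis(F|K)$ is infinite over $K$ and that $\s$ is not special. Then there are a function field $B$ and an infinite Galois extension $E|B$ with finite branch locus such that $\s(E)\subset E\,\s(B)$.
\end{prop}
\begin{proof}
Take $t$ and $s$ from Lemma \ref{lemma: index} and Proposition \ref{prop: group}. Put $B=A_{[-s,t]}$ and
$$H=R_0N_{-s}\cap U_{[-s,t]}=(R_0\cap P_t)N_{-s}.$$
Let $E$ be the Galois closure of $F^H$ over $B$. By (\ref{eq: groups}) and (\ref{eq: R}) we have $H\cap U_*=N$. So $H$ has infinite index in $U_{[-s,t]}$, and $E|B$ is infinite.

Let $U'=U_{[-s,t+1]}=\Gal(F/B\s(B))$. Since $\alpha(H)=(R_1\cap P_{t+1})N_{1-s}$, Lemma \ref{lemma: index} and (\ref{eq: groups}) give
$$\alpha(H)\cap U'=(R_1\cap P_{t+1})N_{-s}=(R_0\cap P_{t+1})N_{-s}=H\cap U'.$$
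Moreover $\Gal(F/\s(B))=P_{t+1}N_{1-s}=U'\alpha(H)$. Therefore
$$\Gal(F/\s(E))=\bigcap_{u\in U'}u\,\alpha(H)\,u^{-1}\ \supset\ \bigcap_{u\in U'}u(H\cap U')u^{-1}\ \supset\ \Gal(F/E)\cap U',$$
which means that $\s(E)\subset E\,\s(B)$.

It remains to bound the branch locus. Let $g\in U_{[-s,t]}$ fix a place $v$, and put $x=v_{-s}$. It suffices to show that $g\in H$ whenever $x$ lies outside a certain finite set. If $x$ is free, then $g$ is conjugate under $N_{-s}\subset H$ to an element of $\I_t\subset H$, by Lemma \ref{lemma: spreading} (i). If $d<e$, this finishes the proof by Lemma \ref{lemma: trapped} (ii).

So let $d=e$ and let $x$ be trapped. By Lemmas \ref{lemma: trapped} (iii) and \ref{lemma: components}, we may assume that all paths starting at $x$ have only regular edges and that the component of $x$ is infinite. For $j\geq-s$, the set $S$ of vertices that can be reached from $v_j$ is then infinite. Otherwise the $d|S|$ edges with source in $S$ would be all the edges with target in $S$, and $S$ would be a finite component containing $x$.

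By K\"onig's lemma and Lemma \ref{lemma: paths} (i), there is thus $u_j\in P_j$ such that $u_jv$ visits infinitely many vertices after time $j$. The element $u_jgu_j^{-1}\in U_{-s}$ fixes $u_jv$, whose path passes through $x$ at time $-s$. So it lies in $V_{-s}$ by Lemma \ref{lemma: paths} (ii), and in $N_{-s}$ by Lemma \ref{lemma: wandering}. A cluster point $u$ of the $u_j$ lies in $U_*$ and satisfies $ugu^{-1}\in N_{-s}$. As $U_*$ normalizes $N_{-s}$, we get $g\in N_{-s}\subset H$.
\end{proof}

\section{Infinite covers of curves}\label{section: covers}

The automorphism $\s$ plays no role in this section.

\begin{theo}\label{theo: descent}
Let $E$ be an infinite Galois extension of a function field $B$, with finite branch locus. Let $Y_0,Y_1,\ldots$ be smooth curves over $k$ with function fields in $F$. Suppose that $E\,\Omega(Y_n)$ is a finite extension of $\Omega(Y_n)$ for every $n$. Then $\bigcap_n\Omega(Y_n)$ contains an infinite Galois extension of a function field.
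\end{theo}

\subsection{Reduction to Riemann surfaces}

After replacing $B$ by a finite extension inside $E$, we may assume that each inertia group of $E|B$ is trivial or infinite. Let $X$ be the curve of $B$ with the branch points removed. Choose a function field $B_n\supset B\,k(Y_n)$ with $E\subset B_n\Omega(Y_n)$. Replace $Y_n$ by its \'etale cover with function field $B_n\cap\Omega(Y_n)$, and let $f_n\colon W_n\to Y_n$ be the normalization of $Y_n$ in $B_n$. Then $f_n$ is finite and surjective on \'etale fundamental groups. As $EB_n$ is unramified over $W_n$, the inclusion $B\subset B_n$ defines a morphism $b_n\colon W_n\to X$. The resulting homomorphism from the \'etale fundamental group of $W_n$ to $\Gal(E/B)$ factors through that of $Y_n$.

These curves and morphisms are defined over a countable algebraically closed field, and \'etale fundamental groups do not change under extension of such a field. So we may assume $k\subset\C$. Suppose that the conclusion of the theorem holds over $\C$, with an infinite Galois extension $E'|D$. Then $D\subset\C(Y_n')$ for finite \'etale covers $Y_n'\to Y_n$, and these are defined over $k$. By Lemma \ref{lemma: intersection}, $D'=\bigcap k(Y_n')$ is a function field with $D\subset D'\C$. The infinite Galois extension $E'D'|D'\C$ lies in every $\Omega(Y_n)\C$. Since $\Gal(F\C/D'\C)=\Gal(F/D')$, it comes from an extension of $D'$ as required.

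\emph{For the rest of the section $k=\C$, and $\pi_1$ is the topological fundamental group.} The image of $f_{n*}\colon\pi_1(W_n)\to\pi_1(Y_n)$ has finite index and is dense in the profinite completion, so $f_{n*}$ is surjective. Let $\Lambda$ be the quotient of $\pi_1(X)$ by the normal closure of all the groups $b_{n*}(\ker f_{n*})$. It is finitely generated, and it is infinite because it has dense image in $\Gal(E/B)$.

\begin{lemma}\label{lemma: indicable}
The theorem holds if a subgroup of finite index in $\Lambda$ maps onto $\Z$.
\end{lemma}
\begin{proof}
We may take this subgroup to be normal. Pass to the corresponding finite \'etale covers of $X$, $W_n$ and $Y_n$. We may then assume that a non-zero homomorphism $H_1(X,\Q)\to\Q$ vanishes on all $b_{n*}(\ker f_{n*})$.

For a smooth curve $Y$ let $J(Y)$ be its generalized Jacobian \cite{Ser}, a semi-abelian variety with the same first homology as $Y$. Since $f_{n*}$ is surjective, $J(W_n)\to J(Y_n)$ is surjective with connected kernel $J_n$, and $H_1(J_n,\Z)$ is the image of $\ker f_{n*}$. So the quotient $J$ of $J(X)$ by the sum of the images of the $J_n$ is non-zero. The Albanese map $a\colon X\to J$ is surjective on $H_1$, and each $a\circ b_n$ factors through a morphism $Y_n\to J$. Let $D$ be the function field of the image of $a$. The division points of $a\in J(D)$ generate an infinite Galois extension of $D$. It lies in each $\Omega(Y_n)$, because multiplication by an integer on $J$ is finite \'etale.
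\end{proof}

\subsection{Harmonic functions that descend}

Let $S\to X$ be the covering with group $\Lambda$. Near each puncture of $X$ choose a coordinate $e^{2\pi i(x+iy)}$ with $y\geq0$, such that these ends are disjoint. Fix a conformal metric on $X$ that equals $dx^2+dy^2$ on the ends. Let $X_T$ be the compact set obtained by removing the parts $y>T$, and let $S_T$ be its preimage in $S$.

Fix $n$ and drop it from the notation. Let $\tilde Y$ be the universal cover of $Y$, and let $\tilde W=W\times_Y\tilde Y$. This surface is connected, with fundamental group $\ker f_*$. The map $\tilde f\colon\tilde W\to\tilde Y$ is finite, and $b$ has lifts $\tilde b\colon\tilde W\to S$, which are permuted by $\Lambda$. For a harmonic function $h$ on $S$, let $h^{\tilde b}$ be $h\circ\tilde b$ minus its average over the fibres of $\tilde f$, taken with multiplicities. This is a harmonic function on $\tilde W$ whose sums over the fibres vanish. We say that $h$ \emph{descends} if $h^{\tilde b}=0$ for all $n$ and all lifts $\tilde b$.

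\begin{lemma}\label{lemma: bounded}
If all the functions $h^{\tilde b}$ are bounded, then $h$ descends. In particular, every bounded harmonic function descends.
\end{lemma}
\begin{proof}
Let $u=h^{\tilde b}$. The supremum of $|u|$ over the fibres of $\tilde W\to W$ is a bounded continuous subharmonic function on the algebraic curve $W$. So it is a constant $c$. Fix $w\in\tilde W$. A suitable sequence of translates of $u$ by deck transformations converges locally uniformly to a harmonic function $u_\infty$ with $|u_\infty(w)|=c$. By the maximum principle $u_\infty$ is constant. Its sums over the fibres of $\tilde f$ vanish, so $c=0$.
\end{proof}

The following construction is that of \cite{LS}.

\begin{lemma}\label{lemma: measures}
Let $\Lambda$ act on a non-empty compact metrizable space $\Xi$. There are probability measures $\lambda_z$ on $\Xi$, for $z\in S$, such that $\lambda_{\gamma z}=\gamma\lambda_z$ and $z\mapsto\int\psi\,d\lambda_z$ is harmonic for every continuous $\psi$.
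\end{lemma}
\begin{proof}
Let $(H_t)$ be the heat semigroup of $S$. It preserves constants, since the metric is complete with bounded curvature. For $\varphi\in L^\infty(S)$, let $\Pi\varphi$ be the weak-$*$ limit of $T^{-1}\int_0^TH_t\varphi\,dt$ along a fixed ultrafilter as $T\to\infty$. Then $\Pi$ is linear, positive, unital and $\Lambda$-equivariant, and its values are harmonic. Fix $\xi\in\Xi$ and a Borel fundamental domain $\mathcal D\subset S$. Define $\int\psi\,d\lambda_z=(\Pi\varphi)(z)$, where $\varphi$ equals $\psi(\gamma\xi)$ on $\gamma\mathcal D$.
\end{proof}

\begin{prop}\label{prop: harmonic}
There is a non-constant real harmonic function on $S$ that has bounded gradient and descends.
\end{prop}
\begin{proof}
If $\Lambda$ is not amenable, it acts on a compact metrizable space without invariant measure. Lemma \ref{lemma: measures} then gives a non-constant bounded harmonic function. Its gradient is bounded, and it descends by Lemma \ref{lemma: bounded}.

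Suppose that $\Lambda$ is amenable. Being infinite, it does not have property (T). By \cite[Theorem 6.1]{Sha}, it therefore has an affine isometric action on a real Hilbert space $\mathcal H$ without almost fixed points. That is, there are $\varepsilon>0$ and a finite subset of $\Lambda$ such that every point is moved at least $\varepsilon$ by some element of the subset. Let $\rho$ be the linear part of the action. Below, $T$ is large and the positive constants $c$ and $C$ do not depend on $T$.

\medskip

Step 1: Harmonic maps on $S_T$. Let $\ell_j$ be the infimum of the displacement of the monodromy around the $j$-th puncture, and put $L=\sum\ell_j^2$. The differential of an equivariant Lipschitz map $h\colon S_T\to\mathcal H$ is a $1$-form on $X_T$ with values in the flat bundle of $\rho$. It satisfies
\begin{equation}\label{eq: lower}
\int_{X_0}\|dh\|^2\geq c,\qquad\int_{X_T\smallsetminus X_0}\|\partial_xh\|^2\geq LT.
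\end{equation}
The first inequality follows from the absence of almost fixed points and the Poincar\'e inequality. The second holds because a horizontal segment of length one joins a point to its image under the monodromy. On the other hand, for every $\delta>0$ there is an equivariant Lipschitz map on $S$ which, for $y\geq1$ on the $j$-th end, is independent of $y$ and has speed at most $\ell_j+\delta$. So the infimum of $\int_{X_T}\|dh\|^2$ is at most $LT+o(T)$.

Take the element of least norm in the $L^2$-closure of the affine space of these differentials. It is weakly co-closed, and it is a limit of forms that are exact on $S_T$. So it is the differential of a harmonic map $h_T$ on the interior of $S_T$, and each $h_T\circ\gamma-\rho(\gamma)h_T$ is constant. The inequalities (\ref{eq: lower}) pass to the closure. Hence
\begin{equation}\label{eq: energy}
\int_{X_T}\|dh_T\|^2=O(T),\qquad\int_{X_T\smallsetminus X_0}\|\partial_yh_T\|^2=o(T).
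\end{equation}
We normalize $h_T$ to vanish at a fixed point of $S_0$.

\medskip

Step 2: Pointwise bounds. Let $m_T$ be the maximum of $\|dh_T\|$ on $X_0$. By (\ref{eq: lower}), (\ref{eq: energy}) and the mean value inequality, $c\leq m_T=O(\sqrt T)$. On each end, $\|dh_T\|$ and $\|\partial_yh_T\|$ are subharmonic. By (\ref{eq: energy}) there is a height between $T/2$ and $T$ at which $\|dh_T\|\leq C$. So the maximum principle gives
\begin{equation}\label{eq: gradient}
\|dh_T\|\leq Cm_T\quad\text{on }S_{T/2}.
\end{equation}
Along a vertical line in an end, the Cauchy--Schwarz and mean value inequalities give
$$\int_1^{T/2}\|\partial_yh_T\|\,dy\leq C\sqrt T\Big(\int_{X_T\smallsetminus X_0}\|\partial_yh_T\|^2\Big)^{1/2}=o(T).$$
Call a subset of $S$ \emph{narrow} if it is contained in the union of a compact set and finitely many lifts of half-strips $[x_0,x_1]\times[0,\infty)$. We have shown that $\|h_T\|\leq Cm_T$ on any fixed compact set, and that $\|h_T\|=o(T)$ uniformly on the intersection of $S_{T/2}$ with any fixed narrow set.

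\medskip

Step 3: Approximate descent. Fix $n$ and a lift $\tilde b$. Choose ends for $Y$ as we did for $X$. Let $\eta\colon W\to[0,\infty)$ be the pull-back of the function that equals the height on the ends of $Y$ and $0$ elsewhere. Near a puncture of $W$, both $f$ and $b$ are given by a power of a local coordinate times a unit. This has two consequences. First, $b$ maps $\{\eta\leq cT\}$ into $X_{T/2}$ for a suitable $c$. Second, if $\mathcal D\subset\tilde Y$ consists of a compact set and one half-strip for each end, and its translates cover $\tilde Y$, then $\tilde b(\tilde f^{-1}(\mathcal D))$ is narrow.

The map $u_T=h_T^{\tilde b}$ is defined above $\{\eta\leq cT\}$, and deck transformations act on it through $\rho$. So $\|u_T\|$ is a subharmonic function on $\{\eta\leq cT\}\subset W$. By Step 2 it is at most $Cm_T$ where $\eta=0$, and it is uniformly $o(T)$. Since $\eta$ is harmonic on the ends, the maximum principle yields
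\begin{equation}\label{eq: approx}
\|u_T\|\leq Cm_T+o(1)\,\eta.
\end{equation}

\medskip

Step 4: Passing to the limit. Choose a unit vector $\xi_T\in\mathcal H$ such that $\langle h_T,\xi_T\rangle$ has gradient at least $m_T/2$ at some point of a fixed compact subset of $S$. By (\ref{eq: gradient}), a subsequence of the functions $\langle h_T,\xi_T\rangle/m_T$ converges locally uniformly to a non-constant harmonic function $h$ on $S$ with bounded gradient. By (\ref{eq: approx}) and $m_T\geq c$, every $h^{\tilde b}$ is bounded. So $h$ descends by Lemma \ref{lemma: bounded}.
\end{proof}

\subsection{The common quotient}

\begin{proof}[Proof of Theorem \ref{theo: descent}]
By Lemma \ref{lemma: indicable} we may assume that no subgroup of finite index in $\Lambda$ maps onto $\Z$. Then every virtually solvable quotient of $\Lambda$ is finite.

Let $\mathcal O$ be the $\Lambda$-stable set of holomorphic functions on $S$ that descend. Every descending real harmonic function $h$ is the real part of an element of $\mathcal O$. Indeed, $h\circ\tilde b$ comes from a harmonic function on the simply connected surface $\tilde Y$. So $\tilde b^*\partial h$ has a primitive that is constant on the fibres of $\tilde f$. By the definition of $\Lambda$, the images of the maps $\tilde b$ generate $H_1(S,\Z)$. Hence $\partial h$ is exact, and its primitive descends. In particular, by Proposition \ref{prop: harmonic}, $\mathcal O$ contains a non-constant function $\varphi_0$ with bounded differential.

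We now form the Riemann surface of $\mathcal O$, as in \cite{Roy}. Consider the union of the one-dimensional components of the analytic set
$$\{(z,z')\in S\times S\,|\ \varphi(z)=\varphi(z')\text{ for all }\varphi\in\mathcal O\}.$$
It is a closed equivalence relation whose projections are open. In a local coordinate in which $\varphi_0$ is a constant plus a power, it is the orbit relation of a finite group of rotations. So the quotient is a Riemann surface $\bar S$, and the quotient map $q\colon S\to\bar S$ is holomorphic. All elements of $\mathcal O$ factor through $q$, hence so do all bounded harmonic functions. Comparing local sections of $\tilde f$, we see that $q\circ\tilde b$ is constant on the fibres of $\tilde f$. The group $\Lambda$ acts on $\bar S$; let $\bar\Lambda$ be its image in $\operatorname{Aut}(\bar S)$.

The group $\bar\Lambda$ is infinite. Otherwise $\varphi_0$ would be a holomorphic function on a finite cover of $X$ with at most logarithmic growth at the punctures, hence constant. So $\bar\Lambda$ is not virtually solvable. The surface $\bar S$ is not compact. The plane, the punctured plane, the punctured disc and the annuli have virtually solvable automorphism groups. Thus either $\bar S$ is the upper half plane $\HH$, or $\pi_1(\bar S)$ is non-abelian. In the second case $\bar S$ is hyperbolic and $\operatorname{Aut}(\bar S)$ acts properly discontinuously.

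We claim that $\bar\Lambda$ is discrete in the first case. Suppose that distinct elements $\gamma_j\in\bar\Lambda\subset\mathrm{PSL}_2(\mathbb R)$ tend to $1$. The matrix entries of $\bar\Lambda$ generate a finitely generated domain. By \cite[Lemma 2.1]{BG}, any infinite subset of such a domain is unbounded under some embedding of the domain into a local field $\mathbb K$. So, after passing to a subsequence, we may assume $\gamma_j\to\infty$ in $\mathrm{PGL}_2(\mathbb K)$. Apply Lemma \ref{lemma: measures} to $\Xi=\mathbb P^1(\mathbb K)$. The measure $\lambda_z$ depends only on $q(z)$, and it does so continuously. Hence $\gamma_j\lambda_z\to\lambda_z$ weakly. But a subsequence of the $\gamma_j$ converges pointwise on $\Xi$ to a map with at most two values. So $\lambda_z$ is supported on at most two points. By the minimum principle its support does not depend on $z$, and it is therefore $\bar\Lambda$-invariant. This makes $\bar\Lambda$ virtually solvable, a contradiction.

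In both cases $\bar S/\bar\Lambda=\HH/\Delta$ for a Fuchsian group $\Delta$, and $q$ induces a non-constant map $p\colon X\to\HH/\Delta$ that lifts to the universal covers. By the Schwarz--Pick lemma, the monodromy around each puncture of $X$ is trivial, elliptic or parabolic. So $p$ extends holomorphically to the compactification of $X$, with values in $\HH/\Delta$ with its cusps added. This surface is therefore compact. Thus $\HH/\Delta$ is an orbifold $(D,\nu)$ with $D\subset\C(X)$ and $\chi(D,\nu)<0$.

For each $n$, the map $q\circ\tilde b_n$ factors through an equivariant holomorphic map $\tilde Y_n\to\bar S$. So $p\circ b_n$ factors through a morphism $Y_n\to\HH/\Delta$ that lifts locally to $\bar S$. Hence $D\subset\C(Y_n)$, and the ramification index at each point of $Y_n$ is a multiple of the value of $\nu$ below it. By Abhyankar's lemma, $\Omega(D,\nu)\subset\Omega(Y_n)$ for all $n$.
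\end{proof}

\section{The finiteness theorem}\label{section: main}

By a \emph{Shimura curve} we mean an orbifold curve over $\bar\Q$ that becomes $\HH/\Delta$ over $\C$, for an arithmetic Fuchsian group $\Delta$. Every such quotient has a model over $\bar\Q$. A \emph{Hecke correspondence} on it is the image of the graph of an element of the commensurator of $\Delta$. Equivalently, it is an irreducible self-correspondence whose normalization, with a suitable orbifold structure, covers the Shimura curve through both projections. Hecke correspondences are defined over $\bar\Q$, and they are permuted by the Galois group of a field of definition of the curve. Margulis' theorem \cite[Chapter IX]{Mar} states that the commensurator of a non-arithmetic lattice in $\mathrm{PSL}_2(\mathbb R)$ is again a lattice.

We first record how to obtain large strong cores over $K$ from covers of a function field that need not lie in $K$.

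\begin{lemma}\label{lemma: converse}
Let $B$ be a function field. Suppose that for infinitely many primes $\ell$ there is a finite Galois extension $E|B$ of degree divisible by $\ell$ such that $\s^r(E)\subset EB_\Z$ for some $r\geq1$. Then $\pis(F|K)$ is infinite over $K$.
\end{lemma}
\begin{proof}
Let $K'$ be the Galois closure of $K^*B_\Z$ over $K^*$. It is generated by the translates under powers of $\s$ of one finite Galois extension of $K^*$. So $\Gal(K'/K^*)$ embeds into a product of copies of one finite group. Also $K^*|A$ is a tower with steps of degrees $d$ and $e$. Hence for large $\ell$, all finite subextensions of $K'|K^*$ and of $K'|B$ have degree prime to $\ell$.

Take such an $\ell$ and an extension $E$ as in the statement. Then $\ell$ divides $[EK':K']$. Let $L$ be the Galois closure over $K^*$ of $K'E\,\s(E)\cdots\s^{r-1}(E)$. It is an inversive $\s$-field, finite over $K'$. Put $G=\Gal(L/K^*)$, and let $G_1$ be the centralizer in $G$ of the finite normal subgroup $Q=\Gal(L/K')$. The subgroup $G_1\cap Q$ is central in $G_1$, and the quotient has order prime to $\ell$. By the Schur--Zassenhaus theorem, $G_1$ is the direct product of a finite $\ell$-group and a characteristic subgroup $G_2$ of order prime to $\ell$. The group $G_2$ is open and normal in $G$ and stable under $\alpha$. Its index is divisible by $\ell$, because $|Q|$ is. So $L^{G_2}$ is a finite $\s$-field extension of $K^*$ of degree at least $\ell$. The claim follows from Lemma \ref{lemma: cores}.
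\end{proof}

\begin{theo}\label{theo: main}
Let $k$ be an algebraically closed inversive $\s$-field of characteristic zero. Let $K|k$ be a finitely $\s$-generated extension of transcendence degree one, and let $F$ be an algebraic closure of $K$ with an extension of $\s$. The following are equivalent:
\begin{enumerate}
\item $\pis(F|K)$ is an infinite extension of $K$.
\item $\s$ is special.
\item At least one of the following holds.
\begin{enumerate}
\item There is a function field $B$ with $\s(B)=B$ that has positive genus or at least two $\s$-periodic places.
\item There is $z\in F\smallsetminus k$ with $\s(z)^m=cz^n$, where $c\in k^\times$ and $m,n$ are non-zero integers. Or there is a non-constant point $a\in Y(F)$ of an elliptic curve $Y$ over $k$ with $m\,\s(a)=\phi(a)+c$, where $m\geq1$, $\phi\colon Y\to{}^\s Y$ is an isogeny and $c\in{}^\s Y(k)$.
\item There are $r\geq1$, a Shimura curve $X$ defined over a number field on which $\s^r$ is the identity, and a non-constant point $a\in X(F)$ such that $(a,\s^r(a))$ lies on a Hecke correspondence.
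\end{enumerate}
\end{enumerate}
\end{theo}
\begin{proof}
(i)$\Rightarrow$(ii). By Lemma \ref{lemma: cores}, condition (i) says that $M|K^*$ is infinite. This condition and (ii) are unchanged when $\s$ is replaced by $\s^{-1}$. So we may assume $d\leq e$. Suppose that $\s$ is not special, and take $E|B$ from Proposition \ref{prop: curve}. Let $Y_0$ be the curve of $B$ with the branch points removed, and let $Y_n=\s^{-n}(Y_0)$. By induction $\s^n(E)\subset EB_{[0,n]}$, so $E\subset\Omega(Y_n)B_{[-n,0]}$. Theorem \ref{theo: descent} gives an infinite Galois extension $E'$ of a function field $D$ such that $\s^n(E')\subset\Omega(Y_0)$ for all $n\geq0$.

Let $C=D_{[0,r]}$ be Markov, with degrees $d'$ and $e'$. Then $d'/e'=d/e\leq1$. The compositum $\Omega'$ of the $\s^n(E')$, $n\geq0$, is Galois over $C_{[0,\infty)}$ and satisfies $\s(\Omega')\subset\Omega'$. It is infinite over $C$, and it has finite branch locus because it lies in $\Omega(Y_0)$. Let $\Omega''$ be its Galois closure over $C$. By the Markov property,
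$$\Gal(F/C_1)=\Gal(F/C_{[0,1]})\cdot\Gal(F/C_{[1,\infty)}).$$
The second factor preserves $\s(\Omega')$, and the first factor maps $\s(\Omega')$ into $\Omega''$. Therefore $\s(\Omega'')\subset\Omega''$.

Let $\nu$ and $\mu$ record the orders of the inertia groups of $\Omega''$ over $C$ and over $C_{[0,1]}$. Since $\Omega''\subset\Omega(C,\nu)$, we have $\chi=\chi(C,\nu)\leq0$. The orbifold $(C_{[0,1]},\mu)$ covers $(C,\nu)$, so its Euler characteristic is $d'\chi$. Now apply (\ref{eq: RH}) to $C_1\subset C_{[0,1]}$, where $C_1$ carries the structure $\s\nu$ transported from $C$. The left side is $(e'-d')\chi\leq0$. Every term on the right is non-negative, because $\s(\Omega'')\subset\Omega''$. So all terms vanish, and $(C_{[0,1]},\mu)$ also covers $(C_1,\s\nu)$. Thus $\Omega(C,\nu)=\s(\Omega(C,\nu))$, and $\s$ is special after all.

\medskip

(ii)$\Rightarrow$(iii). Let $\Omega=\Omega(B,\nu)$ be $\s$-stable. For every $i$, the field $BB_i$, with the orders of the inertia groups of $\Omega$ as orbifold structure, covers both $(B,\nu)$ and $(B_i,\s^i\nu)$.

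Suppose $\chi(B,\nu)=0$. After passing to a cover, $\Omega=\Omega(Y)$ where $Y$ is $\mathbb G_m$ or an elliptic curve. Then $B\s(B)$ is the function field of a finite \'etale cover of both $Y$ and ${}^\s Y$. Such a cover is again a group of the same kind, and the two projections are isogenies followed by translations. This gives (b).

Suppose $\chi(B,\nu)<0$. The orbifold and the correspondence are defined over a countable algebraically closed inversive $\s$-subfield of $k$, so we may assume $k\subset\C$ as a field. Then $(B\C,\nu)=\HH/\Delta$ for a lattice $\Delta$, and each $B_i\C$ is the function field of a lattice commensurable with $\Delta$. If $\Delta$ is arithmetic, some $\s^r$ is the identity on a field of definition of this Shimura curve, and its generic point satisfies (c). Otherwise all these lattices lie in the commensurator of $\Delta$, which is a lattice. By Lemma \ref{lemma: intersection}, $B'=\bigcap_{i\in\Z}B_i$ is a function field and $\Omega$ is Galois over it. Clearly $\s(B')=B'$, and the branch locus of $\Omega|B'$ is finite and $\s$-stable. As $\Omega|B'$ is infinite, $B'$ has positive genus or there are at least two branch points. This gives (a).

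\medskip

(iii)$\Rightarrow$(i). We verify the hypothesis of Lemma \ref{lemma: converse}. In case (a), remove a finite $\s$-stable set of places from the curve of $B$ so that its Euler characteristic is at most $0$. Let $E$ be the maximal abelian \'etale extension of exponent $\ell$. In case (b), let $\ell\nmid m$ and adjoin to $B=k(z)$ or $B=k(a)$ an $\ell$-th root of $z$ or an $\ell$-division point of $a$. In both cases $\s(E)\subset E\,\s(B)$.

In case (c), put $\tau=\s^r$ and $B=k(a)$. The pairs $(\tau^i(a),\tau^{i+1}(a))$ lie on the finitely many Galois conjugates of the given Hecke correspondence. Let these be defined by $g_1,\ldots,g_m$. The group $\langle\Delta,g_1,\ldots,g_m\rangle$ is finitely generated and linear in characteristic zero. So for almost all $\ell$ it is virtually residually a finite $\ell$-group \cite[Theorem 4.7]{Weh}. It therefore has a normal subgroup $\Delta'$ of finite index such that $\ell$ divides $[\Delta:\Delta\cap\Delta']$. By normality, the cover $\HH/(\Delta\cap\Delta')\to X$ has the same pull-back under the two projections of each of these correspondences. Let $E^{(i)}$ be the field generated over $k$ by the points of this cover above $\tau^i(a)$. Then $E^{(i)}B_\Z$ does not depend on $i$. The cover is defined over a number field, so $\tau^j(E^{(0)})=E^{(j)}$ for some $j\geq1$. Thus $E=E^{(0)}$ has the required properties.
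\end{proof}

Conditions (ii) and (iii) do not mention $K$, and condition (i) does not depend on the extension of $\s$ to $F$. We call $K$ \emph{special} if they hold.

\section{Applications}\label{section: applications}

\subsection{The compatibility problem}

Two $\s$-field extensions of $K$ are compatible if they embed over $K$ into a common $\s$-field. By \cite[Theorem 3.6]{TW}, this happens if and only if their strong cores are compatible.

\begin{cor}\label{cor: compatibility}
If $K$ is not special, there is a finite Galois extension $L|K$ with the following property. Two algebraically closed $\s$-field extensions of $K$ are compatible if and only if the $\s$-field structures they induce on $L$ are isomorphic over $K$. In particular, any family of pairwise incompatible $\s$-field extensions of $K$ has at most $[L:K]$ members.
\end{cor}
\begin{proof}
Let $L=\pis(F|K)$, which is finite over $K$ by Theorem \ref{theo: main}. The strong core of an algebraically closed $\s$-field extension of $K$ is a copy of the field $L$, with one of the $[L:K]$ extensions of $\s$. Since $L|K$ is Galois, two such $\s$-fields are compatible if and only if they are isomorphic. For the last claim, embed each member of the family into an algebraically closed $\s$-field.
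\end{proof}

\subsection{Strongly minimal sets}

Let $\mathcal U$ be an $\aleph_1$-saturated model of $\mathrm{ACFA}_0$, and let $f\in\mathcal U[z_0,z_1]$ be non-zero. A solution $a\notin\mathcal U$ of $f(z,\s(z))=0$ in an extension of $\mathcal U$ generates a $\s$-field $\mathcal U\langle a\rangle$ of transcendence degree one. We call $a$ special if this $\s$-field is.

\begin{cor}\label{cor: minimal}
If $f(z,\s(z))=0$ has no special solution, then its set of solutions in $\mathcal U$ is finite or a finite union of strongly minimal sets.
\end{cor}
\begin{proof}
The difference ideal of a solution $a\notin\mathcal U$ is minimal among the reflexive prime difference ideals containing $f(z,\s(z))$, because a proper specialization lowers the transcendence degree. By the Ritt--Raudenbush theorem \cite{Coh} there are finitely many such ideals. The type of $a$ over $\mathcal U$ is determined by the isomorphism type of the algebraic closure of $\mathcal U\langle a\rangle$ as a $\s$-field extension of $\mathcal U\langle a\rangle$ (\cite{CH99}, \cite[1.3]{CH17}). By Corollary \ref{cor: compatibility}, the equation therefore lies in only finitely many non-algebraic types over $\mathcal U$. If there is at least one, partition the solution set into definable pieces, each lying in exactly one of them. Every definable subset of a piece is finite or cofinite in it. By saturation the pieces are strongly minimal.
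\end{proof}

\subsection{A test for special equations}

A single orbit often suffices to show that $K$ is not special.

\begin{prop}\label{prop: test}
Suppose that $K$ is special. Let $v$ be a place of $F$ such that $v_i$ leaves every finite set as $i\to\pm\infty$. Then the value group $v(A_i^\times)$ is the same for all $i$ with $|i|$ large.
\end{prop}
\begin{proof}
Let $\Omega=\Omega(B,\nu)$ be $\s$-stable. If $v_0$ lies outside a certain finite set, then $AB|A$, $AB|B$ and $\Omega|B$ are unramified at $v$, so $v(A^\times)=v(\Omega^\times)$. Applying $\s^i$, we get $v(A_i^\times)=v(\Omega^\times)$ whenever $v_i$ lies outside this set.
\end{proof}

\begin{ex}
Let $1\leq m<n$ be coprime, and let $K=k\langle z\rangle$, where $z$ is transcendental and
$$\s(z)^m=z^n+2.$$
Put $z_i=\s^i(z)$ and $A=k(z)$. At a pole of $z$ the valuation of $z_i$ is $(n/m)^i$ times that of $z$. So $A$ is Markov with $d=m$ and $e=n$, and any sequence of transcendental elements satisfying $z_{i+1}^m=z_i^n+2$ generates a field isomorphic to $K^*$.

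We choose such a sequence in $\bar\Q[[t]]$, with $z_0=t$ and constant terms $c_i$. For $i\geq1$ we take $c_i$ to be a positive real number, and then $c_i\to\infty$. For $i\geq 1$ the number $c_{-i}$ has valuation $m^{i-1}/n^i$ at every place above $2$. So $c_i\neq0$ for $i\neq0$, the required roots exist in $\bar\Q[[t]]$, and no Galois orbit contains infinitely many $c_i$. For the $t$-adic place $v$, the vertex $v_i$ is the point $\s^{-i}(c_i)$, which leaves every finite set. The series $z_i-c_i$ has order $n$ for $i\geq1$ and order $m$ for $i\leq-1$. By Proposition \ref{prop: test}, $K$ is not special.

Thus, for example, $\s(z)^2=z^3+2$ has only finitely many \ssetale{} field extensions over every $k$, and it defines a finite union of strongly minimal sets in $\mathcal U$.
\end{ex}

\end{document}
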